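\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,enumerate,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\V}{\mathrm V}
\newcommand{\GEN}[1]{\langle #1\rangle}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\SO}{\mathrm{SO}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Zassenhaus Conjecture fails for simple groups]{Zassenhaus Conjecture on torsion units fails for $\SL(3,3)$ and for all simple groups of Lie rank at least three}
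\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16U60, 16S34, 20C05, 20C33}

\begin{document}

\begin{abstract}
A conjecture of H.J. Zassenhaus predicts that, for a finite group $G$, each torsion unit of augmentation $1$ in $\Z G$ is conjugate within $\Q G$ to a group element.
We show that it fails for $\SL(3,3)$, of order $5616$, for the alternating groups of degree at least $8$, and for every finite simple group of Lie type of Lie rank at least $3$.
We also treat most families of Lie rank $2$.
It follows that, with finitely many exceptions, a non-abelian finite simple group satisfying the conjecture is of the form $\PSL(2,q)$, $\PSL(3,q)$, $\PSU(3,q)$, $\PSp(4,3^f)$, ${}^2B_2(q)$ or ${}^2G_2(q)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group.
We write $\V(\Z G)$ for the group of units of $\Z G$ whose augmentation is $1$, and we call two elements of $\Z G$ \emph{rationally conjugate} when some unit of $\Q G$ conjugates one to the other.
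Much of the work on torsion units has been guided by the following conjecture \cite{Zas}:

\begin{quote}
\textbf{Zassenhaus Conjecture:} Each element of finite order in $\V(\Z G)$ is rationally conjugate to some $g\in G$.
\end{quote}

The conjecture is true for nilpotent groups \cite{Wei}, for cyclic-by-abelian groups \cite{CMR} and for groups of order less than $144$ \cite{Small}.
Eisele and Margolis disproved it with a series of metabelian groups, the smallest of which has order $2^7\cdot3^2\cdot5\cdot7^2\cdot19^2>10^8$ \cite{EM18}.
For simple and quasisimple groups the results in the literature are positive, but confined to rank one.
They cover $A_5$ and $A_6$ \cite{LP,HerA6}, the groups $\PSL(2,q)$ for special values of $q$ \cite{HerBr,BM17,MRS,EM22} and, by a theorem of del R\'io and Serrano, the groups $\SL(2,p)$ and $\SL(2,p^2)$ for every prime $p$ \cite{RS}.
The closest approach to a simple counterexample that we know of in the literature is a unit of order $15$ in $\Z_{(3,5)}\PSL(2,16)$, constructed in \cite{EM22}, which cannot be realized over $\Z$.

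The aim of this paper is to show that, among simple groups of Lie type, the conjecture can only hold in very small rank.
By \emph{Lie rank} we mean the rank of the $BN$-pair.

\begin{theorem}\label{main}
There is a constant $q_0$ such that the Zassenhaus Conjecture fails for each of the following finite simple groups:
\begin{enumerate}
\item\label{mAlt} the alternating groups $A_n$ with $n\ge 8$;
\item\label{mRank} all the simple groups of Lie type of Lie rank at least $3$;
\item\label{mG2} $G_2(q)$ for $q>2$, and ${}^3D_4(q)$ for every $q$;
\item\label{mThree} $\PSL(n,3^f)$ and $\PSU(n,3^f)$ for $n\ge3$ and $f\ge1$;
\item\label{mLarge} $\PSU(4,q)$, $\PSU(5,q)$ and ${}^2F_4(q)$ for $q>q_0$, and $\PSp(4,q)$ for $q>q_0$ with $3\nmid q$.
\end{enumerate}
In each case the integral group ring has a unit of order $6$ whose non-zero partial augmentations are $1$, $1$ and $-1$.
\end{theorem}

The smallest groups in the list are $\SL(3,3)$ and $\SU(3,3)$, of orders $5616$ and $6048$.
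The proof applies equally to $S_n$ for $n\ge8$ and to $\SL(n,q)$ for $n\ge4$.
So, in view of \cite{RS}, the only $n\ge 2$ for which $\SL(n,p)$ satisfies the conjecture for all primes $p$ is $n=2$.
The only alternating group left undecided is $A_7$ (see \cite{BM21}).
Combining Theorem~\ref{main} with the Classification of Finite Simple Groups gives the following.

\begin{theorem}\label{Classification}
With finitely many exceptions, every non-abelian finite simple group satisfying the Zassenhaus Conjecture is one of
$$\PSL(2,q),\qquad {}^2B_2(q),\qquad {}^2G_2(q),\qquad \PSp(4,3^f),\qquad \PSL(3,q) \text{ or } \PSU(3,q) \text{ with } 3\nmid q.$$
Moreover, every Lie type other than $A_1$, ${}^2B_2$ and ${}^2G_2$ contains infinitely many counterexamples.
\end{theorem}

We do not claim that the groups listed in Theorem~\ref{Classification} satisfy the conjecture, and we do not compute $q_0$.

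All our units come from one construction.
We take non-conjugate elements $a,b\in G$ of the same order and an element $t$ commuting with $a$.
Over each $\ell$-adic group ring we then bring the matrix $\diag(at,b)$ to a triangular form with $a$ as one diagonal entry.
The other diagonal entry is a unit with the partial augmentations of $at-a+b$.
This is possible whenever one inequality holds on all simple modules in characteristic $\ell$.
For $\ell>3$ the inequality is one of the constraints of the HeLP Method \cite{LP,HerBr}.
For $\ell\le 3$ it concerns Jordan blocks, as do the lattice method \cite{HerA6,BM17} and its reversal for blocks of defect one \cite{EM22}, but it involves no hypothesis on defect groups.
The passage from local to global units follows the idea of \cite[Section~6]{EM18}.

Section~\ref{SecRing} contains the construction.
In Section~\ref{SecGroup} we list the facts about finite groups that we use and examine three auxiliary groups.
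The basic counterexamples are obtained in Sections~\ref{SecThree}, \ref{SecFour} and~\ref{SecLarge}, and Theorem~\ref{main} is deduced from them in Section~\ref{SecProof}.

\section{Ring theoretical preliminaries}\label{SecRing}

Throughout, $\ell$ is a prime, $\Z_\ell$ is the ring of $\ell$-adic integers and $k$ is an algebraic closure of $\F_\ell$.
Modules are finitely generated, and $S^H$ denotes the fixed space of a subgroup or an element $H$ on a module $S$.
The partial augmentation of $x=\sum_{h\in G} x_hh$ at $g\in G$ is $\varepsilon_g(x)=\sum_{h\in g^G}x_h$.
It is invariant under rational conjugation.
Hence a torsion element of $\V(\Z G)$ with a negative partial augmentation contradicts the Zassenhaus Conjecture.

We need the following known results.

\begin{enumerate}[(A)]
\item\label{Double} \cite[Section~2]{EM18}
Let $F$ be a field of characteristic $0$ and $C=\GEN{c}$ a group of order $6$.
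For $x\in FG$ with $x^6=1$, let $[x]$ be the $F(G\times C)$-module $FG$ on which $G$ acts by left multiplication and $c$ by right multiplication by $x$.
Every $F(G\times C)$-module which is free of rank one over $FG$ has this form.
Moreover, $[x]\cong[x']$ if and only if $x$ and $x'$ are conjugate in $FG$.
The character of $[x]$ takes the value $|C_G(g)|\,\varepsilon_g(x^i)$ at $(g^{-1},c^i)$.

\item\label{Norm} \cite[Theorem~33.4]{Rei}
The reduced norm of a central simple algebra over a finite extension of $\Q_\ell$ is surjective.

\item\label{Strong} \cite[Theorem~51.13]{CR} (Strong Approximation).
Suppose that no simple component of $\Q G$ is a totally definite quaternion algebra.
For each prime $\ell$ let $\beta_\ell\in\Q_\ell G$ have reduced norm $1$, with $\beta_\ell=1$ for almost all $\ell$.
Then there is $\beta\in(\Q G)^\times$ with $\beta\in\beta_\ell(\Z_\ell G)^\times$ for every $\ell$.
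\end{enumerate}

By a \emph{triple} in $G$ we mean elements $(a,t,b)$ such that $at=ta$, the elements $a$ and $b$ have order $r$, and $t$ has order $s$, where $\{r,s\}=\{2,3\}$.
We put $\hat t=1+t+\dots+t^{s-1}$.
For a $kG$-module $S$ and $\eta\in k$ with $\eta^r=1$ let
$$\kappa_\eta(S)=\dim\{v\in S : av=\eta v,\ \hat t\,v=0\}
\qquad\text{and}\qquad
\rho_\eta(S)=\dim\Big(\sum_{i=0}^{r-1}\eta^{-i}b^i\Big)S.$$
If $\ell\ne r$ then $\rho_\eta(S)$ is the multiplicity of $\eta$ as an eigenvalue of $b$.
If $\ell=r$ then $\eta=1$ and $\rho_1(S)$ is the number of Jordan blocks of $b$ of size $r$.
In both cases $\rho_\eta(S)=\frac1r\dim S$ when $S$ is free over $\GEN b$.
As $a$ and $t$ are powers of $at$, the numbers $\kappa_\eta(S)$ and $\rho_\eta(S)$ depend only on the Jordan forms of $at$ and of $b$ on $S$.

We call the triple \emph{$\ell$-admissible} if
\begin{equation}\label{Key}
\kappa_\eta(S)\le\rho_\eta(S)
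\end{equation}
for every simple $kG$-module $S$ and every $\eta\in k$ with $\eta^r=1$.
We call it \emph{admissible} if it is $\ell$-admissible for every prime $\ell$ and, in addition,
\begin{equation}\label{Fixed}
\text{the element of order $3$ in $\{t,b\}$ fixes a non-zero vector in each simple $\C G$-module.}
\end{equation}
Condition \eqref{Fixed} can be checked over $k$ for any one prime $\ell\nmid|G|$.
The trivial module always satisfies \eqref{Key} and \eqref{Fixed}.

\begin{lemma}\label{Additive}
If $S'$ is a submodule of $S$ then
$$\kappa_\eta(S)\le\kappa_\eta(S')+\kappa_\eta(S/S')\qquad\text{and}\qquad\rho_\eta(S)\ge\rho_\eta(S')+\rho_\eta(S/S').$$
In particular, an $\ell$-admissible triple satisfies \eqref{Key} on every $kG$-module, and it is $\ell$-admissible in every finite group containing $G$.
\end{lemma}

\begin{proof}
The first inequality holds because taking the common kernel of $a-\eta$ and $\hat t$ is left exact.
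For the second, if $x\in kG$ then $xS$ maps onto $x(S/S')$ with a kernel containing $xS'$.
\end{proof}

\begin{lemma}\label{Local}
If $(a,t,b)$ is $\ell$-admissible then there is $u_\ell\in\Z_\ell G$ with $u_\ell^6=1$ and $[u_\ell]\oplus[a]\cong[at]\oplus[b]$ over $\Q_\ell$.
\end{lemma}

\begin{proof}
Let $R=\Z_\ell G$. We first find $y\in\Z G$ such that
\begin{equation}\label{Row}
by=ya\qquad\text{and}\qquad R\,\hat t+Ry=R.
\end{equation}

Let $S$ be a simple $\F_\ell G$-module and let $F_S\subseteq k$ be its endomorphism field.
Let $D$ be a cyclic group of order $r$.
We make $S$ into $F_SD$-modules $S_a$ and $S_b$ by letting a generator of $D$ act as $a$ and as $b$, respectively.
The kernel $K$ of $\hat t$ on $S$ is a submodule of $S_a$. Let $I$ be its injective hull.
After extending scalars from $F_S$ to $k$, the indecomposable injective module on whose socle the generator acts as $\eta$ occurs $\kappa_\eta(k\otimes_{F_S} S)$ times as a summand of $I$, and $\rho_\eta(k\otimes_{F_S} S)$ times as a summand of $S_b$.
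By \eqref{Key} and the Noether--Deuring Theorem, $I$ is isomorphic to a direct summand of $S_b$.

Extending the inclusion $K\to I$ to $S_a$, we obtain a homomorphism $y_S:S_a\to I\to S_b$ which is injective on $K$.
It factors through the projective module $I$, so it is a trace:
$$y_S=\sum_{i=0}^{r-1}b^{-i}w_S\,a^i\quad\text{for some } w_S\in\End_{F_S}(S).$$
The ring $\Z G$ maps onto $\prod_S\End_{F_S}(S)$, where $S$ runs over the isomorphism classes of simple $\F_\ell G$-modules.
Choose $w\in\Z G$ acting as $w_S$ on each $S$, and put $y=\sum_{i=0}^{r-1}b^{-i}wa^i$.
Then $by=ya$.
If $R\,\hat t+Ry$ were contained in a maximal left ideal $\mathfrak m$, then $1+\mathfrak m$ would be a non-zero vector of the simple $\F_\ell G$-module $R/\mathfrak m$ annihilated by both $\hat t$ and $y$.
This contradicts the choice of $y$, and \eqref{Row} follows.

By \eqref{Row}, the homomorphism of left $R$-modules
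$$\phi:R\oplus R\to R,\qquad \phi(v_1,v_2)=v_1\hat t+v_2y,$$
is surjective.
Its kernel $M$ satisfies $M\oplus R\cong R\oplus R$, so $M\cong R$ by the Krull--Schmidt Theorem.
Furthermore,
$$\phi(v_1at,\,v_2b)=v_1\hat t\,a+v_2ya=\phi(v_1,v_2)\,a.$$
Thus the automorphism $(v_1,v_2)\mapsto(v_1at,v_2b)$ preserves $M$.
It acts on $M\cong R$ as right multiplication by some $u_\ell$ with $u_\ell^6=1$.
Over $\Q_\ell$ we obtain an exact sequence $0\to[u_\ell]\to[at]\oplus[b]\to[a]\to0$, which splits.
\end{proof}

\begin{proposition}\label{Criterion}
Let $G$ be a finite group without irreducible complex characters of degree $2$ and let $(a,t,b)$ be an admissible triple in $G$.
\begin{enumerate}
\item\label{Exists} There is $u\in\V(\Z G)$ with $u^6=1$ and
\begin{equation}\label{PA}
\varepsilon_g(u^i)=\varepsilon_g\big((at)^i-a^i+b^i\big)\quad\text{for all } g\in G \text{ and } i\in\Z.
\end{equation}
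\item\label{Push} Let $\pi:G\to H$ be a homomorphism to a finite group such that $\pi(t)\ne1\ne\pi(b)$, and $\pi(a)$ is not conjugate to $\pi(b)$ in $H$.
Then $\pi(u)\in\V(\Z H)$ has order $6$ and its non-zero partial augmentations are $1$, $1$ and $-1$.
In particular, the Zassenhaus Conjecture fails for $H$.
\end{enumerate}
\end{proposition}

\begin{proof}
\eqref{Exists} By Lemma~\ref{Local}, $[a]$ is a direct summand of $[at]\oplus[b]$ over $\Q_\ell$, and hence over $\Q$.
A complement is free of rank one over $\Q G$, so by \eqref{Double} it is $[u_0]$ for some $u_0\in\Q G$.
Again by \eqref{Double}, $u_0$ satisfies \eqref{PA} and is conjugate to $u_\ell$ in $\Q_\ell G$.
So for each $\ell$ there is $\beta_\ell\in(\Q_\ell G)^\times$ with $\beta_\ell^{-1}u_0\beta_\ell\in\Z_\ell G$.
We take $\beta_\ell=1$ whenever $u_0\in\Z_\ell G$, which is the case for almost all $\ell$.

We claim that the other $\beta_\ell$ can be chosen of reduced norm $1$.
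Let $z$ be the element of order $3$ in $\{t,b\}$, and consider the idempotents $e_\pm=\frac16\sum_{i=0}^5(\pm u_0)^i$.
By \eqref{PA}, the element $e_++e_-=\frac13(1+u_0^2+u_0^4)$ has the same character values as $\frac13(1+z+z^2)$.
By \eqref{Fixed}, for each simple component $A$ of $\Q_\ell G$, one of $e_+$ and $e_-$ has a non-zero projection $e$ to $A$.
For $x\in(eAe)^\times$, the unit $x+(1_A-e)$ of $A$ commutes with $u_0$, and its reduced norm is the reduced norm of $x$ in $eAe$.
By \eqref{Norm} this can be any non-zero element of the center of $A$.
The claim follows by multiplying $\beta_\ell$ on the left by a suitable unit commuting with $u_0$.

As $G$ has no irreducible character of degree $2$, we may apply \eqref{Strong} and obtain $\beta$.
Then $u=\beta^{-1}u_0\beta$ lies in $\Z_\ell G$ for all $\ell$, and so in $\Z G$.
It satisfies \eqref{PA}, and therefore it has augmentation $1$.

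\eqref{Push} The elements $\pi(at)$, $\pi(a)$ and $\pi(b)$ lie in three different classes, since only the first has order divisible by $s$.
This gives the partial augmentations of $\pi(u)$.
The powers $\pi(u)^r$ and $\pi(u)^s$ have the partial augmentations of $\pi(t)^r$ and $\pi(b)^s$, so neither of them is $1$.
\end{proof}

We only apply Proposition~\ref{Criterion} to quasisimple groups $G\not\cong\SL(2,5)$.
These have no irreducible complex character of degree $2$.

\section{Group theoretical preliminaries}\label{SecGroup}

From now on $q$ is a power of a prime $p$, and $\omega$ is a primitive cube root of unity in the field under consideration.
We use the following known facts.

\begin{enumerate}[(A)]
\setcounter{enumi}{3}
\item\label{Steinberg} \cite{Ste}
If $\ell=p$ then the simple modules of $\SL(n,q)$, $\SU(n,q)$ and $\SP(4,q)$ over $k$ are restrictions of simple modules of $\SL(n,k)$, $\SL(n,k)$ and $\SP(4,k)$, respectively.
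In particular, for $q$ odd, those of $\Omega(5,q)\cong\PSp(4,q)$ extend to $\SO(5,k)$.

\item\label{Simples} \cite{Atlas,ModAtlas}
In each of the following cases $V$ is the natural module.
\begin{itemize}
\item For $\ell=3$, the non-trivial simple modules of $\SL(3,3)$ are, up to duality, $V$, $S^2V$, the section of dimension $7$ of $V\otimes V^*$, a direct summand of dimension $15$ of $S^2V\otimes V^*$, and a projective module.
\item For $\ell=2$, those of $\SL(4,2)$ are, up to duality, $V$, $\Lambda^2V$, the section of dimension $14$ of $V\otimes V^*$, a complement of $\Lambda^3V$ in $V\otimes\Lambda^2V$, and a projective module of dimension $64$.
\item For $\ell=2$, those of $S_6\cong\SP(4,2)$ are $V$ (the non-trivial composition factor of the permutation module), its twist $V'$ by an outer automorphism, and a projective module.
\end{itemize}

\item\label{GG} \cite[Theorem~8.1.3]{Car}
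Let $q$ be a power of $3$ and $U$ a Sylow $3$-subgroup of $\SU(3,q)$.
The character of $\SU(3,q)$ induced from a non-trivial linear character of $U$ is multiplicity-free.

\item\label{Embed} \cite{Atlas,BHR,Kle}
The group $\SU(3,3)\cong G_2(2)'$ has rational-valued irreducible characters $\chi_6$, $\chi_7$ and $\chi_{14}$, of the indicated degrees.
Their values are $-3,-2,5$ at a transvection and $0,1,-1$ at a regular unipotent element.
For $p\ne3$ this group embeds in $\SP(6,p)$ with Brauer character $\chi_6$.
It also embeds in $G_2(p)$, with Brauer characters $\chi_7$ and $\chi_{14}$ on the $7$-dimensional Weyl module and on the Lie algebra.

\item\label{Tits} \cite{Atlas,ModAtlas}
The Tits group $T={}^2F_4(2)'$ has two classes of involutions.
An element of $2A$ centralizes an element of order $5$ and inverts another one, and an element of $2B$ centralizes an element of order $3$ and inverts one of order $13$.
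(This can be seen in the subgroups $5^2{:}4A_4$ and $13{:}6$.)
For $\ell=2$, the non-trivial non-projective simple $kT$-modules have dimensions $26$ and $246$.
Their Brauer characters take the values $-1,1,0$ and $3,-4,-1$, respectively, on the elements of orders $3,5,13$.

\item\label{Ree} \cite{Shi,Mal}
The group ${}^2F_4(q)$ has a maximal parabolic subgroup $P$ with $|O_2(P)|=q^{11}$ and Levi complement $\SL(2,q)\times C_{q-1}$.
The center of $O_2(P)$ contains a normal subgroup $Q$ of $P$ which is a natural $\SL(2,q)$-module.
A one-dimensional subspace $X$ of $Q$ is the center of a Sylow $2$-subgroup, and it is normalized by the other maximal parabolic subgroup containing that Sylow subgroup.
There are two classes of involutions, represented in $X$ and in the Levi complement, with centralizers of orders $q^{12}(q-1)(q^2+1)$ and $q^{10}(q^2-1)$.
There is one class of elements of order $3$, with centralizer $\SU(3,q)$, and hence one class of elements of order $6$.

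\item\label{Generation} \cite{GS}
There is an absolute constant $c_0$ such that each simple group $\PSp(4,q)$, $\PSU(4,q)$ or ${}^2F_4(q)$ is generated by at most $c_0$ conjugates of any non-trivial element.

\item\label{SL2} \cite[Chapter~9]{Bon}
If $p>3$ then each non-trivial irreducible $2$-Brauer character of $\SL(2,q)$ has degree at least $\frac{q-1}2$, and has absolute value at most $2$ on the elements of order $3$.
\end{enumerate}

If $A$ is an abelian $\ell'$-subgroup of $G$ then a $kG$-module $S$ is the direct sum of its eigenspaces $S_\psi$, with $\psi\in\Hom(A,k^\times)$.
We use two observations without further mention.
First, if $x$ has prime order and normalizes $A$, then the sum of the $S_\psi$ with $\psi$ not fixed by $x$ is a free direct summand of $S$ over $\GEN x$.
Second, a common eigenvector of a group normalizing $A$ is determined by its components in one $S_\psi$ from each orbit.

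\begin{lemma}\label{Auxiliary}
\begin{enumerate}
\item\label{Monomial} Let $D$ be the group of $6\times6$ diagonal matrices with diagonal entries $\pm1$ and determinant $1$, and let $\Gamma=D\rtimes A_6$.
The triple
$$a=(123),\qquad t=\diag(-1,-1,-1,-1,1,1),\qquad b=(123)(456)$$
is $\ell$-admissible in $\Gamma$ for every odd $\ell$.
Moreover, for $\ell$ odd, $b$ fixes a non-zero vector in every $k\Gamma$-module on which $D$ acts non-trivially.
\item\label{S6} The triple $a=(45)$, $t=(123)$, $b=(12)(34)$ is $\ell$-admissible in $S_6$ for every $\ell\ne3$.
\item\label{TitsTriple} Every triple in $T$ with $a\in 2B$ and $b\in 2A$ is $2$-admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a non-trivial simple module.

\eqref{Monomial} The characters of $D$ are the maps $\psi_I(x)=\prod_{i\in I}x_i$, where $I\subseteq\{1,\dots,6\}$ is determined up to complementation.
Those occurring in $S$ form one $A_6$-orbit and have a common multiplicity $m$.
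If $D$ acts trivially then $\hat t$ acts as $2$, so $\kappa_\eta(S)=0$.
Otherwise the orbit is given by $|I|=1$, $2$ or $3$.
The sets with $\psi_I(t)=-1$ are, respectively, the sets $\{i\}$, the sets $\{i,5\}$ and $\{i,6\}$, and the sets $\{i,5,6\}$, with $i\le4$.
They form $2$, $4$ and $2$ orbits under $\GEN a$, so $\kappa_\eta(S)$ is at most $2m$, $4m$ and $2m$ in the three cases.
On the other hand, $\GEN b$ has $2$, $5$ and $3$ regular orbits, so $\rho_\eta(S)$ is at least $2m$, $5m$ and $3m$.
These regular orbits also give the last statement.

\eqref{S6} Suppose that $\ell=2$ and use \eqref{Simples}.
Double and triple transpositions act freely on $V$.
Hence $S$ is free over $\GEN b$ and $\rho_1(S)=\frac12\dim S$.
If $S\not\cong V$ then $S$ is also free over $\GEN a$, so $\kappa_1(S)\le\frac12\dim S$.
If $S=V$ then the kernel of $\hat t$ has dimension $2$, and the same bound holds.

Suppose that $\ell\ge5$ and let $\chi$ be the Brauer character of $S$. Then
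$$6\big(\rho_\eta(S)-\kappa_\eta(S)\big)=\chi(1)+2\chi(t)+\eta\big(3\chi(b)-2\chi(a)+2\chi(at)\big).$$
Up to multiplication by the sign character, $\chi$ is a column of the following table.
The first six columns are ordinary characters, and the last occurs only for $\ell=5$.
$$\begin{array}{c|rrrrrrr}
\chi(1)&1&5&5&9&10&16&8\\
\chi(t)&1&2&-1&0&1&-2&-1\\
\chi(a)&1&3&1&3&2&0&2\\
\chi(at)&1&0&1&0&-1&0&-1\\
\chi(b)&1&1&1&1&-2&0&0
\end{array}$$
Each column satisfies $\chi(1)+2\chi(t)\ge3|\chi(b)|+2|\chi(a)-\chi(at)|$.
This inequality is unchanged by the sign character and implies \eqref{Key}.

\eqref{TitsTriple} For an involution $x$, let $n_x$ be the number of its Jordan blocks of size $1$ on $S$.
As $S=S^t\oplus\ker\hat t$, we have
$$\rho_1(S)=\tfrac12(\dim S-n_b)\qquad\text{and}\qquad\kappa_1(S)\le\tfrac12(\dim S-\dim S^t+n_a).$$
So it suffices to show that $n_a+n_b\le\dim S^t$.
This is clear if $S$ is projective.
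If $x$ inverts an element $g$ of odd order then $n_x\le\dim S^g$.
Thus \eqref{Tits} gives $n_a\le2$, $n_b\le6$ and $\dim S^t=8$ if $\dim S=26$.
It gives $n_a\le18$, $n_b\le46$ and $\dim S^t=84$ if $\dim S=246$.
\end{proof}

\section{Dimension three}\label{SecThree}

In this section $q$ is a power of $3$, and either $G=\SU(3,q)$, or $q=3$ and $G=\SL(3,3)$.
In the unitary case we use the form whose Gram matrix is the antidiagonal permutation matrix.
Let $U$ be the group of upper unitriangular matrices in $G$, let $Z$ be its center, and put
$$Y=\left\{\begin{pmatrix}1&\alpha&-\alpha^2/2\\0&1&-\alpha\\0&0&1\end{pmatrix}:\alpha\in\F_q\right\},\qquad t=\diag(-1,1,-1).$$
Then $t$ centralizes $Z$ and inverts both $U/Z$ and the subgroup $Y$.
We fix a transvection $a\in Z\setminus\{1\}$ and a regular unipotent element $b\in Y\setminus\{1\}$.

\begin{proposition}\label{DimThree}
The triple $(a,t,b)$ is admissible in $G$.
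\end{proposition}

\begin{proof}
Let $S$ be a non-trivial simple $kG$-module.

\underline{Suppose that $\ell=3$.}
The Jordan forms of $at$ and $b$ on the natural module $V$ do not depend on $G$.
So, by \eqref{Steinberg} and Lemma~\ref{Additive}, we may assume that $G=\SL(3,3)$, and we go through the list in \eqref{Simples}.
Here $\kappa_1(S)$ is the number of Jordan blocks of $a$ on the $(-1)$-eigenspace $S^-$ of $t$.
Writing $J_i$ for a block of size $i$, we have
$$V^-\cong(S^2V)^-\cong J_2,\qquad (V\otimes V^*)^-\cong J_2\oplus J_2,\qquad (S^2V\otimes V^*)^-\cong \big((J_3\oplus J_1)\otimes J_2\big)\oplus J_2,$$
and likewise for the duals.
Thus $\kappa_1(S)$ is at most $1,1,2,4$ when $\dim S=3,6,7,15$, respectively.

As $V$ is free over $\GEN b$, so is each direct summand of a tensor product with $V$ or $V^*$.
Hence $\rho_1(S)=1,2,5$ when $\dim S=3,6,15$.
The module of dimension $7$ consists of the matrices of trace zero modulo scalars.
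In a basis of $V$ permuted by $b$, the matrices with zero diagonal give a free $\GEN b$-submodule of rank $2$, so $\rho_1(S)\ge2$.
Finally, if $S$ is projective then $\kappa_1(S)\le\dim S^a=\frac13\dim S=\rho_1(S)$.

\underline{Suppose that $\ell\ne3$.}
For each of the $q-1$ non-trivial characters $\theta$ of $Z$, the group $U$ has exactly one irreducible character over $\theta$.
It has degree $q$ and vanishes outside $Z$.
The diagonal subgroup of $G$ permutes these characters transitively, so they have a common multiplicity $z$ in $S$.
As $G$ is simple, $z\ge1$.
We have
$$S=S^U\oplus W\oplus\bigoplus_{\theta\ne1}S_\theta,$$
where $W$ is the sum of the eigenspaces of the non-trivial linear characters of $U$.
Each $S_\theta$ is a free $kY$-module of rank $z$. In particular, \eqref{Fixed} holds.

As $t$ inverts $Y$ and $U/Z$, the kernel of $1+t$ has dimension at most $z\frac{q+1}2$ on $S_\theta$, and dimension $\frac12\dim W$ on $W$.
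If $\eta\ne1$ then there are $\frac q3$ characters $\theta$ with $\theta(a)=\eta$, so
$$\kappa_\eta(S)\le\frac q3\cdot z\,\frac{q+1}2\le z\,\frac{q(q-1)}3\le\rho_\eta(S).$$
For $\eta=1$ we have
\begin{align*}
\kappa_1(S)&\le\dim S^U+\tfrac12\dim W+\Big(\frac q3-1\Big)z\,\frac{q+1}2,\\
\rho_1(S)&=\dim S^U+\dim W^b+z\,\frac{q(q-1)}3.
\end{align*}
So it remains to prove that
\begin{equation}\label{Remaining}
\tfrac12\dim W-\dim W^b\le z\,\frac{q^2+3}6.
\end{equation}

Let $G=\SU(3,q)$.
The element $\diag(\lambda,\lambda^{q-1},\lambda^{-q})$ acts on $U/Z\cong\F_{q^2}$ as multiplication by $\lambda^{2-q}$, and $\gcd(q-2,q^2-1)=1$.
Hence the $q^2-1$ non-trivial linear characters of $U$ have a common multiplicity $m$ in $S$.
Exactly $\frac{q^2}3-1$ of them are trivial on $b$, so the left side of \eqref{Remaining} is $m\frac{q^2+3}6$.
Let $e\in\Z[\omega,\frac13]U$ be the idempotent of one of these characters.
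By \eqref{GG}, $e\C Ge$ is commutative, and hence so is $ekGe$.
Since $eS$ is zero or a simple $ekGe$-module, $m=\dim eS\le1\le z$, as required.

Let $G=\SL(3,3)$.
Let $A$ be the subgroup of $U$ formed by the matrices which differ from the identity only in the first row, or the one formed by those which differ from it only in the last column.
The eight non-trivial characters of $A$ are conjugate under $N_G(A)$.
Those which are non-trivial on $Z$ have multiplicity $z$ in $S$, so all eight have multiplicity $z$.
Therefore each non-trivial linear character of $U$ has multiplicity at most $z$.
The four linear characters which are non-trivial on both simple root subgroups are conjugate under diagonal matrices, and two of them are trivial on $b$.
So together they contribute $0$ to the left side of \eqref{Remaining}.
The other four contribute at most $2z$, which is the right side.
\end{proof}

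As $a$ and $b$ are not conjugate, Proposition~\ref{Criterion} already shows that the Zassenhaus Conjecture fails for $\SL(3,3)$ and $\SU(3,3^f)$.

\section{Dimension four}\label{SecFour}

In this section $p\ne3$ and $G=\SL(4,p)$, with natural module $V$.
We write the elements of $G$ in $2\times2$ blocks.
Let $g\in\SL(2,p)$ have order $3$ and put
$$a=\begin{pmatrix}g&0\\0&g\end{pmatrix},\qquad b=\begin{pmatrix}g&0\\0&1\end{pmatrix},\qquad
t=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\text{ if } p>3,\qquad t=\begin{pmatrix}1&1\\0&1\end{pmatrix}\text{ if } p=2.$$

\begin{proposition}\label{DimFour}
The triple $(a,t,b)$ is admissible in $G$.
\end{proposition}

\begin{proof}
Let $S$ be a non-trivial simple $kG$-module, and let $Q$ be the abelian group of the matrices $\left(\begin{smallmatrix}1&A\\0&1\end{smallmatrix}\right)$.
For $\ell\ne p$ we index the characters of $Q$ by the matrices $B\in M_2(\F_p)$, using the pairing $\tr(AB)$.
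Then $\diag(h_1,h_2)$ acts on them by $B\mapsto h_2Bh_1^{-1}$.
Write $S=S^Q\oplus S'$, where $S'=\bigoplus_{B\ne0}S_B$, and let $d'=\dim S'>0$.
As $1$ is not an eigenvalue of $g$, the element $b$ fixes no $B\ne0$. Thus
\begin{equation}\label{Third}
\rho_\eta(S')=\frac{d'}3\qquad(\ell\ne p),
\end{equation}
and \eqref{Fixed} holds. The element $a$ acts on the matrices $B$ as conjugation by $g$.

\underline{Suppose that $p=2$ and $\ell\ne2$.}
Here $t\in Q$ acts on $S_B$ as $(-1)^{\tr B}$.
The nine matrices of rank one have a common multiplicity $m_1$ in $S$, and the six invertible ones have a common multiplicity $m_2$.
The matrices of trace $1$ are $g$, $g^2$ and six matrices of rank one, and the latter form two $\GEN a$-orbits.
Hence $\kappa_\eta(S)\le2m_1+2m_2\le3m_1+2m_2=\frac{d'}3\le\rho_\eta(S)$.

\underline{Suppose that $p=\ell=2$.}
On the modules listed in \eqref{Simples}, the eigenvalues $1,\omega,\omega^2$ have the following multiplicities.
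$$\begin{array}{c|ccccc}
\dim S&4&6&14&20&64\\\hline
a&0,2,2&4,1,1&6,4,4&4,8,8&24,20,20\\
b&2,1,1&2,2,2&4,5,5&6,7,7&20,22,22
\end{array}$$
The modules of dimensions $4$, $20$ and $64$ are free over $\GEN t$.
For them, $\kappa_\eta(S)$ is half of the entry in the first row, and \eqref{Key} holds.
For the other two it suffices to show that $1+t$ has rank at least $2$ on $S^a$.
If $S=\Lambda^2V$ then $S^a$ is the tensor product of the two eigenspaces of $a$ on $V$, which is free of rank $2$ over $\GEN t$.
If $\dim S=14$ then $S^a$ is a six-dimensional section of the eight-dimensional free $\GEN t$-module $(V\otimes V^*)^a$, so the rank is at least $4-2$.

\underline{Suppose that $p>3$ and $\ell\ne p$.}
Let $L=\{\diag(1,h):h\in\SL(2,p)\}$.
The dimension of $S_B$ is constant on each $L$-orbit $\{hB : h\in\SL(2,p)\}$.
An orbit of invertible matrices has $p(p^2-1)$ elements, and at most $|C_{\SL(2,p)}(g)|\le p+1$ of them commute with $g$.
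An orbit of matrices of rank one consists of the $p^2-1$ products $vw$ of a non-zero column $v$ with a fixed row $w$.
If $vw$ commutes with $g$ then $v$ lies in an eigenspace of $g$ determined by $w$, which leaves at most $p-1$ choices.
So the sum $f$ of the dimensions of the $S_B$ with $B\ne0$ and $gB=Bg$ satisfies $f\le\frac{d'}{p+1}\le\frac{d'}6$.
As $t$ maps $B$ to $-B$, the $\GEN{a,t}$-orbit of $B\ne0$ has length $2$ if $gB=Bg$ and length $6$ otherwise.
Therefore
\begin{equation}\label{TwoNinths}
\kappa_\eta(S')\le\frac{d'-f}6+\frac f2\le\frac{2d'}9.
\end{equation}

Now let $W=S^Q$. On $W^L$ the element $t$ is trivial and $a$ acts as $b$, so $\kappa_\eta(W^L)\le\rho_\eta(W^L)$.
Indeed, the left side is $0$ if $\ell\ne2$, and the two sides are equal if $\ell=2$.

To bound $\dim W/W^L$, let $E$ be the group of order $p^3$ formed by the unipotent matrices which differ from the identity only in the last column.
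Its non-trivial characters are conjugate under $N_G(E)$, so they have a common multiplicity $m$ in $S$.
As $E\cap Q$ has index $p$ in $E$ and $W\subseteq S^{E\cap Q}$, we obtain
$$\dim W/W^{E\cap L}\le(p-1)m\qquad\text{and}\qquad d'\ge(p^3-p)m.$$
Since $L$ is generated by two conjugates of $E\cap L$, it follows that
$$\dim W/W^L\le2(p-1)m\le\frac{2d'}{p^2+p}\le\frac{d'}{15}.$$
Now apply Lemma~\ref{Additive} to the group $\GEN{a,t,b}$, together with \eqref{Third} and \eqref{TwoNinths}. This gives
$$\rho_\eta(S)-\kappa_\eta(S)\ge\frac{d'}3-\frac{2d'}9-\frac{d'}{15}>0.$$

\underline{Suppose that $p=\ell>3$.}
The action on $\Lambda^2V$ gives a surjection $\SL(4,k)\to\SO(6,k)$ with kernel $\{\pm1\}$.
The images of $at$ and $b$ have eigenvalues $1,1,-1,-1,-\omega,-\omega^2$ and $1,1,\omega,\omega,\omega^2,\omega^2$.
So they are conjugate in $\SO(6,k)$ to the corresponding elements of the monomial group $\Gamma$ of Lemma~\ref{Auxiliary}.\eqref{Monomial}.
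Let $\tilde\Gamma$ and $\tilde D$ be the preimages of $\Gamma$ and $D$.
By \eqref{Steinberg} and Lemma~\ref{Additive}, we may replace $at$ and $b$ by conjugates in $\tilde\Gamma$ lifting the triple of that lemma, and assume that $S$ is a simple $k\tilde\Gamma$-module.

If $-1$ acts trivially on $S$ then \eqref{Key} holds by Lemma~\ref{Auxiliary}.\eqref{Monomial}.
Assume otherwise.
The group $\tilde D$ is the central product of a cyclic group of order $4$ with an extraspecial group of order $32$.
Its only simple modules on which $-1$ acts non-trivially are $V$ and $V^*$, and these extend to $\tilde\Gamma$.
By Clifford theory, $S$ is $V\otimes M$ or $V^*\otimes M$ for a $k(\tilde\Gamma/\tilde D)$-module $M$.
The element $t\in\tilde D$ acts trivially on $M$, and $a$ has the two distinct eigenvalues $\omega$ and $\omega^2$ on the $(-1)$-eigenspace of $t$ in $V$ or $V^*$.
Hence $\kappa_\eta(S)\le\dim M$.
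Each cube root of unity is an eigenvalue of $b$ on $V$ and on $V^*$, so $\rho_\eta(S)\ge\dim M$.
\end{proof}

\section{Lie rank two over large fields}\label{SecLarge}

In this section $q$ is large and $G$ is one of the following groups, with the indicated triple.
\begin{enumerate}[(i)]
\item\label{cOdd} $G=\Omega(5,q)$ with $p>3$, for the form $\sum x_i^2$. We take
$$a=\diag(-1,-1,-1,-1,1),\qquad t=(123),\qquad b=\diag(-1,-1,1,1,1).$$
These elements lie in the perfect monomial group $2^4\rtimes A_5$, and hence in $G$.
\item\label{cEven} $G=\SP(4,q)\cong\Omega(5,q)$ with $p=2$. We take the triple of Lemma~\ref{Auxiliary}.\eqref{S6} in $\SP(4,2)$.
\item\label{cRee} $G={}^2F_4(q)$. We take a triple in $T$ as in Lemma~\ref{Auxiliary}.\eqref{TitsTriple}.
\item\label{cSix} $G=\Omega^-(6,q)\cong\SU(4,q)/\{\pm1\}$ with $p>3$ and $q\equiv3\bmod4$, for the form $\sum x_i^2$. We take the triple of Lemma~\ref{Auxiliary}.\eqref{Monomial} in the perfect subgroup $\Gamma$.
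\end{enumerate}

In the orthogonal cases let $P$ be the stabilizer of a singular point $\GEN e$ and let $Q\cong\Hom(e^\perp/\GEN e,\GEN e)$ be its unipotent radical.
This is a quadratic space of dimension $3$ or $4$ over $\F_q$.
Let $X$ be a singular one-dimensional subspace of $Q$, so that $X$ is a long root subgroup.
In case \eqref{cRee} let $P$, $Q$ and $X$ be as in \eqref{Ree}.
By a \emph{line} we mean a one-dimensional subspace of $Q$, excluding in case \eqref{cEven} the radical of the bilinear form.
The constants implied by the symbol $O$ are absolute.

\begin{lemma}\label{AlmostFree}
Let $\ell\ne p$ and let $S$ be a non-trivial simple $kG$-module of dimension $d$.
\begin{enumerate}
\item\label{Lines} $\dim S^Y=O(d/q)$ for every line $Y$.
\item\label{Free} Let $x\in G$ be a non-central involution or, in cases \eqref{cOdd} and \eqref{cSix}, the permutation matrix $(123)$.
Then $S$ has a free $\GEN x$-summand of codimension $O(d/q)$.
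\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{Lines} We first observe that a hyperplane of $Q$ contains a proportion $O(1/q)$ of the $P$-conjugates of $Y$.
If $\dim Q=2$ then $P$ is transitive on the $q+1$ lines.
If $\dim Q=3$ then the $q+1$ singular lines form one orbit, and a hyperplane contains at most two of them.
The other orbits have at least $\frac{q(q-1)}2$ elements, while a hyperplane contains at most $q+1$ lines.
If $\dim Q=4$ then the $q^2+1$ singular lines form one orbit, and a hyperplane contains at most $q+1$ of them.
The other orbits have at least $\frac{q(q^2+1)}2$ elements, while a hyperplane contains $q^2+q+1$ lines.

The lines on which a given non-trivial character of $Q$ is trivial are those contained in one hyperplane.
Averaging over the conjugates of $Y$ therefore gives
\begin{equation}\label{Close}
\dim S^Y/S^Q=O(d/q).
\end{equation}
The building of $G$ is a bipartite graph of diameter at most $8$.
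Attach conjugates of $Q$ to the vertices of one type and conjugates of $X$ to those of the other, equivariantly, so that each edge gives an inclusion.
Applying \eqref{Close} along a path, we see that $S^X\cap S^{X'}$ has codimension $O(d/q)$ in $S^X$ for every conjugate $X'$ of $X$.
By \eqref{Generation}, at most $c_0$ such conjugates generate the quasisimple group $G$.
As $S^G=0$, we conclude that $\dim S^X=O(d/q)$.
Since $S^Q\subseteq S^X$, the statement follows from \eqref{Close}.

\eqref{Free} Suppose that $x\in P$ and that $[Q,x]$ contains a line $Y$.
The characters of $Q$ fixed by $x$ are trivial on $Y$, so the statement follows from \eqref{Lines}.
This covers the involutions of the Levi complement in case \eqref{cRee}.
It also covers cases \eqref{cOdd} and \eqref{cSix}.
Indeed, there $x$ has an eigenspace of dimension at least $3$ for the eigenvalue $1$ or $-1$, and after conjugation we may assume that this eigenspace contains $e$.
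Its orthogonal complement is non-zero and embeds in $e^\perp/\GEN e$, so $x$ acts non-trivially on $Q$.

Suppose now that $p=2$ and that $x$ lies in a line $Y$.
The non-trivial elements of $Y$ are conjugate, so the Brauer character $\chi$ of $S$ satisfies $d+(q-1)\chi(x)=q\dim S^Y=O(d)$.
Hence $\chi(x)=O(d/q)$, which is the statement because $\ell$ is odd.
Only the short root elements in case \eqref{cEven} remain.
A graph automorphism maps them to long root elements, so it suffices to apply what we have proved to a twist of $S$.
\end{proof}

\begin{proposition}\label{Large}
If $q$ is sufficiently large then the triple $(a,t,b)$ is admissible in $G$ in each of the cases \eqref{cOdd}--\eqref{cSix}.
\end{proposition}

\begin{proof}
Let $S$ be a non-trivial simple $kG$-module of dimension $d$.
We begin with cases \eqref{cOdd}--\eqref{cRee}, where $a$ and $b$ are involutions and $t$ has order $3$.

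\underline{Suppose that $\ell=p$.}
Cases \eqref{cEven} and \eqref{cRee} follow from Lemmas~\ref{Additive} and~\ref{Auxiliary}.
In case \eqref{cOdd}, embed $S_6$ in $\SO(5,k)$ by means of the deleted permutation module tensored with the sign.
Then $(123)(45)$ has eigenvalues $1,-1,-1,-\omega,-\omega^2$ and $(12)(34)$ has eigenvalues $1,1,1,-1,-1$.
So they are conjugate in $\SO(5,k)$ to $at$ and $b$, and we conclude by \eqref{Steinberg} and the same two lemmas.

\underline{Suppose that $\ell\ne p$ and $\ell$ is odd.}
There is a Klein four-group $E\le C_G(a)$ whose involutions are permuted cyclically by $t$.
In case \eqref{cOdd} take the even sign changes of the first three coordinates.
In case \eqref{cEven} take the normal four-group of the symmetric group on $\{1,2,3,6\}$.
In case \eqref{cRee}, an element $t'$ of order $3$ of the Levi complement normalizes such a four-group in $Q$.
It also centralizes an involution $a'\in O_2(P)$, because $q^{11}\not\equiv1\bmod3$.
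Then $a'$ centralizes $Q$, and $a't'$ is conjugate to $at$ by \eqref{Ree}.

Let $W$ be the $\eta$-eigenspace of $a$ on $S$.
By Lemma~\ref{AlmostFree}, both $\dim W$ and $\rho_\eta(S)$ are $\frac d2+O(d/q)$, and $\dim S^E=\frac d4+O(d/q)$.
As $t$ permutes the non-trivial characters of $E$ cyclically,
$$\dim\hat t\,W\ge\tfrac13(\dim W-\dim S^E)=\tfrac d{12}+O(d/q).$$
Hence $\kappa_\eta(S)\le\frac{5d}{12}+O(d/q)$.
For large $q$ this proves \eqref{Key}.
It also shows that $\hat t\,S\ne0$, which gives \eqref{Fixed}.

\underline{Suppose that $\ell=2\ne p$.}
We are in case \eqref{cOdd}, and Lemma~\ref{AlmostFree} applies to $a$, $b$ and $t$.
The kernel of $\hat t$ is a direct summand of $S$ over $\GEN a$, of dimension $\frac{2d}3+O(d/q)$.
So $\kappa_1(S)=\frac d3+O(d/q)$, whereas $\rho_1(S)=\frac d2+O(d/q)$.

\underline{Suppose that we are in case \eqref{cSix}.}
Lemma~\ref{Auxiliary}.\eqref{Monomial} gives \eqref{Fixed}, as well as \eqref{Key} for odd $\ell$. Let $\ell=2$.
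Lemma~\ref{AlmostFree} applies to $a$ and $t$, so $\kappa_\eta(S)=\frac d6+O(d/q)$.
The preimage of order $3$ of $b$ in $\SU(4,q)$ has eigenvalues $\omega,\omega^2,1,1$.
Thus $b$ lies in a subgroup $L\cong\SU(2,q)\cong\SL(2,q)$ containing a conjugate of $X$.
The restriction of $S$ to $L$ has at most $\dim S^X=O(d/q)$ trivial composition factors.
By \eqref{SL2} it has $O(d/q)$ other composition factors, and the Brauer character of $S$ is $O(d/q)$ at $b$ and $b^2$.
Hence $\rho_\eta(S)=\frac d3+O(d/q)$, and \eqref{Key} holds for large $q$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{SecProof}

Let $H$ be one of the groups in Theorem~\ref{main}.
By Proposition~\ref{Criterion}, it suffices to find a group $G$ from Proposition~\ref{DimThree}, \ref{DimFour} or~\ref{Large} and a homomorphism $G\to H$ with central kernel under which $a$ and $b$ have non-conjugate images.
If $H$ is classical, it is enough that $a$ is not conjugate to a scalar multiple of $b$ on the natural module.

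\underline{Suppose that $H=A_n$ with $n\ge8$.}
Take $G=\SL(4,2)\cong A_8$.
The elements $a$ and $b$ represent its two classes of elements of order $3$.
So one is a $3$-cycle and the other is a product of two disjoint $3$-cycles, and they are not conjugate in $S_n$.

From now on $H$ is of Lie type in characteristic $p$.

\underline{Suppose that $p=3$.}
If $H=\PSU(n,q)$ with $n\ge3$, take $G=\SU(3,q)$.
If $H$ is $\PSL(n,q)$ with $n\ge3$, or is symplectic or orthogonal of Witt index at least $3$, take $G=\SL(3,3)$ inside a Levi subgroup.
In these cases the natural module is a direct sum of three-dimensional and trivial $G$-modules.
On it $(a-1)^2=0\ne(b-1)^2$, as required.

If $H$ has type $G_2$, ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_7$ or $E_8$, take $G=\SL(3,3)$ inside a subgroup of type $A_2$ generated by long root subgroups.
Then $a$ is a long root element, so $(a-1)^2$ has rank $1$ on the Lie algebra of the ambient algebraic group.
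The simple $G$-module of dimension $7$ is a section of this Lie algebra.
On it $(b-1)^2=1+b+b^2$ has rank at least $2$, as we saw in the proof of Proposition~\ref{DimThree}.
So $a$ and $b$ are not conjugate in $H$.
This settles \eqref{mThree} and all the other cases with $p=3$.

\underline{Suppose that $p\ne3$ and $H$ is as in \eqref{mRank} or \eqref{mG2}.}
If $H=\PSL(n,q)$ with $n\ge4$, take $G=\SL(4,p)$.
On the natural module, the cube roots of unity have multiplicities $n-4,2,2$ as eigenvalues of $a$, and $n-2,1,1$ as eigenvalues of $b$.
These lists differ even up to reordering.

In all the other cases take $G=\SU(3,3)$ and use \eqref{Embed}.
The groups $\SP(n,q)$ and $\SU(n,q)$ with $n\ge6$ contain $\SP(6,p)$, and the groups $\Omega^\epsilon(n,q)$ with $n\ge7$ contain $G_2(p)$.
The natural module then has Brauer character $\chi_6+(n-6)1_G$ or $\chi_7+(n-7)1_G$.
Either way the multiplicities are $n-6,3,3$ for $a$ and $n-4,2,2$ for $b$, and again these lists differ up to reordering.
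The same computation applies to $G_2(q)$ and ${}^3D_4(q)$, using their modules of dimensions $7$ and $8$.

If $H$ has type $F_4$, $E_6$, ${}^2E_6$, $E_7$ or $E_8$, embed $G_2(p)$ in a subgroup of type $D_4$ generated by long root subgroups.
For $D_4$, the character of the Lie algebra of the ambient algebraic group is the sum of the adjoint character, $j\ge3$ characters of degree $8$, and trivial characters.
So its restriction to $G$ is $\chi_{14}+(j+2)\chi_7$ plus a multiple of $1_G$.
The values at $a$ and $b$ differ by $6-3(j+2)=-3j\ne0$.
This proves \eqref{mRank} and \eqref{mG2}.

\underline{Suppose that $p\ne3$ and $H$ is as in \eqref{mLarge}.}
We choose $q_0$ so that Proposition~\ref{Large} applies for $q>q_0$.

If $H={}^2F_4(q)$, take $G=H$.
By \eqref{Tits}, $a$ centralizes an element of order $3$ and $b$ centralizes one of order $5$.
As $q$ is an odd power of $2$, neither of the centralizer orders of involutions in \eqref{Ree} is divisible by $15$.
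So $a$ and $b$ are not conjugate.

If $H$ is classical and $p=2$, use $\SP(4,q)\le\SU(4,q)\le\SU(5,q)$.
On the natural module $a-1$ has rank $1$ and $b-1$ has rank $2$.

Finally let $p>3$.
The group $G=\Omega(5,q)\cong\PSp(4,q)$ is contained in $\SU(5,q)$ and in $\Omega^-(6,q)$.
In dimension $5$ the eigenspaces of $a$ have dimensions $1$ and $4$, and those of $b$ have dimensions $3$ and $2$.
This deals with $\PSp(4,q)$ and $\PSU(5,q)$.
If $q\equiv1\bmod4$ then $\PSU(4,q)\cong\Omega^-(6,q)$, and in this group $a$ and $b$ have different eigenvalues.
If $q\equiv3\bmod4$ then $\PSU(4,q)\cong\Omega^-(6,q)/\{\pm1\}$ and we use case \eqref{cSix}.
There $a$ and $b$ have order $3$ and have fixed spaces of dimensions $4$ and $2$, so their images are not conjugate.
This completes the proof of Theorem~\ref{main}. \qed

\medskip

The simple groups of Lie rank at most $2$ have types $A_1$, ${}^2A_2$, ${}^2B_2$, ${}^2G_2$, $A_2$, $B_2$, $G_2$, ${}^2A_3$, ${}^2A_4$, ${}^3D_4$ and ${}^2F_4$.
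Comparing this list with Theorem~\ref{main}, and using the Classification of Finite Simple Groups, we obtain Theorem~\ref{Classification}.

\begin{thebibliography}{BHKMS18}

\bibitem[BHKMS18]{Small} A.~B\"achle, A.~Herman, A.~Konovalov, L.~Margolis and G.~Singh, \emph{The status of the Zassenhaus conjecture for small groups}, Exp. Math. \textbf{27} (2018), 431--436.

\bibitem[BHR13]{BHR} J.N.~Bray, D.F.~Holt and C.M.~Roney-Dougal, \emph{The maximal subgroups of the low-dimensional finite classical groups}, Cambridge University Press, 2013.

\bibitem[BM17]{BM17} A.~B\"achle and L.~Margolis, \emph{Rational conjugacy of torsion units in integral group rings of non-solvable groups}, Proc. Edinb. Math. Soc. \textbf{60} (2017), 813--830.

\bibitem[BM20]{BM21} A.~B\"achle and L.~Margolis, \emph{From examples to methods: two cases from the study of units in integral group rings}, arXiv:2006.09031.

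\bibitem[Bon11]{Bon} C.~Bonnaf\'e, \emph{Representations of $\SL_2(\F_q)$}, Springer, 2011.

\bibitem[Car85]{Car} R.W.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

\bibitem[CCNPW85]{Atlas} J.H.~Conway, R.T.~Curtis, S.P.~Norton, R.A.~Parker and R.A.~Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem[CMR13]{CMR} M.~Caicedo, L.~Margolis and \'A.~del R\'io, \emph{Zassenhaus conjecture for cyclic-by-abelian groups}, J. Lond. Math. Soc. \textbf{88} (2013), 65--78.

\bibitem[CR87]{CR} C.W.~Curtis and I.~Reiner, \emph{Methods of representation theory, Vol.~II}, Wiley, 1987.

\bibitem[EM18]{EM18} F.~Eisele and L.~Margolis, \emph{A counterexample to the first Zassenhaus conjecture}, Adv. Math. \textbf{339} (2018), 599--641.

\bibitem[EM22]{EM22} F.~Eisele and L.~Margolis, \emph{Units in blocks of defect 1 and the Zassenhaus conjecture}, arXiv:2212.06634.

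\bibitem[GS03]{GS} R.M.~Guralnick and J.~Saxl, \emph{Generation of finite almost simple groups by conjugates}, J. Algebra \textbf{268} (2003), 519--571.

\bibitem[Her07]{HerBr} M.~Hertweck, \emph{Partial augmentations and Brauer character values of torsion units in group rings}, arXiv:math/0612429.

\bibitem[Her08]{HerA6} M.~Hertweck, \emph{Zassenhaus conjecture for $A_6$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{118} (2008), 189--195.

\bibitem[JLPW95]{ModAtlas} C.~Jansen, K.~Lux, R.~Parker and R.~Wilson, \emph{An atlas of Brauer characters}, Oxford University Press, 1995.

\bibitem[Kle88]{Kle} P.B.~Kleidman, \emph{The maximal subgroups of the Chevalley groups $G_2(q)$ with $q$ odd, the Ree groups ${}^2G_2(q)$, and their automorphism groups}, J. Algebra \textbf{117} (1988), 30--71.

\bibitem[LP89]{LP} I.S.~Luthar and I.B.S.~Passi, \emph{Zassenhaus conjecture for $A_5$}, Proc. Indian Acad. Sci. Math. Sci. \textbf{99} (1989), 1--5.

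\bibitem[Mal91]{Mal} G.~Malle, \emph{The maximal subgroups of ${}^2F_4(q^2)$}, J. Algebra \textbf{139} (1991), 52--69.

\bibitem[MRS16]{MRS} L.~Margolis, \'A.~del R\'io and M.~Serrano, \emph{Zassenhaus conjecture on torsion units holds for $\PSL(2,p)$ with $p$ a Fermat or Mersenne prime}, arXiv:1608.05797.

\bibitem[Rei75]{Rei} I.~Reiner, \emph{Maximal orders}, Academic Press, 1975.

\bibitem[RS19]{RS} \'A.~del R\'io and M.~Serrano, \emph{Zassenhaus conjecture on torsion units holds for $\SL(2,p)$ and $\SL(2,p^2)$}, J. Group Theory \textbf{22} (2019), 953--974.

\bibitem[Shi75]{Shi} K.~Shinoda, \emph{The conjugacy classes of the finite Ree groups of type $(F_4)$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{22} (1975), 1--15.

\bibitem[Ste63]{Ste} R.~Steinberg, \emph{Representations of algebraic groups}, Nagoya Math. J. \textbf{22} (1963), 33--56.

\bibitem[Wei91]{Wei} A.~Weiss, \emph{Torsion units in integral group rings}, J. Reine Angew. Math. \textbf{415} (1991), 175--187.

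\bibitem[Zas74]{Zas} H.J.~Zassenhaus, \emph{On the torsion units of finite group rings}, in: Studies in mathematics (in honor of A.~Almeida Costa), Instituto de Alta Cultura, Lisbon, 1974, 119--126.

\end{thebibliography}
\end{document}
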